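# Leaves and mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an invertible function on a smooth affine variety, we show that the wrapped Fukaya category of its generic fiber is the noncommutative Proj of the wrapped Fukaya category of the variety. Hence, when the variety has a smooth affine mirror, generic fibers of maps to tori are mirror to GIT quotients. We also show that stably polarized quotients by free torus actions are mirror to fibers.

This carries homological mirror symmetry from full rank sub-peelable cluster varieties to those of any rank with generic coefficients, and to symplectic leaves.

We deduce homological mirror symmetry for wild character varieties in every rank and genus, when there is at least one pole and every pole is irregular with regular semisimple leading term. The Fukaya category of the $\mathrm{SL}_n$ variety with generic formal monodromy is equivalent to the derived category of the stable $\mathrm{PGL}_n$ moduli stack with trivial formal monodromy.

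**Contents**

1. Introduction
2. When fibers are Proj
3. Fibers and GIT quotients
4. Torus quotients and fibers
5. Cluster varieties and their leaves
6. Mirror symmetry for wild character varieties

## 1. Introduction

Two operations lead from a cluster variety to a symplectic leaf of the associated Poisson variety: one fixes the values of certain invertible functions, and one divides by a torus. This article shows that homological mirror symmetry exchanges these operations, and so passes to the leaves.

Hu and Shende [HS1, HS2] proved homological mirror symmetry for full rank cluster varieties with sub-peelable exchange matrix. Their examples include the Fock–Goncharov spaces of decorated $\mathrm{SL}_n$ local systems, in which the formal monodromy varies freely. The spaces for which mirror symmetry was proposed as a form of Langlands duality [HT, KW, Wi] are instead the leaves, where the formal monodromy is fixed. These are hyperkähler manifolds: wild character varieties in one complex structure, and moduli of meromorphic Higgs bundles in another [BB]. Mirror theorems for such spaces have been proved for the Painlevé surfaces [BHOS], the affine Toda systems [JY], and those braid varieties which are already symplectic [HS1]. We prove one in every rank and genus.

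**Definition 1.1.** Let $S$ be a compact connected oriented surface with $b\ge1$ boundary circles, and mark $2p_i\ge2$ points on the $i$th circle. Put $p=\sum p_i$ and $k=p-\chi(S)$. We assume $k\ge1$, which excludes only the disk with two marked points. A *Stokes local system* for $\mathrm{SL}_n$ or $\mathrm{PGL}_n$ is a local system on $S$ with a complete flag at each marked point, such that consecutive flags are transverse.

These are the monodromy data of connections on a compact curve with $b$ poles, of orders $p_i+1$ and with regular semisimple leading terms [Bo]. On each boundary interval the two flags split the local system into $n$ lines. At each marked point the graded pieces of the flag identify the lines on its two sides. Going around the circles gives the *formal monodromy*. For $\mathrm{SL}_n$ it is a point of $\mathbb T^b$, where $\mathbb T$ is the diagonal torus.

For generic $\mu\in\mathbb T^b$, the $\mathrm{SL}_n$ Stokes local systems with formal monodromy $\mu$ form a smooth affine variety $\mathcal M_\mu$ of dimension $k(n^2-1)-(p+b)(n-1)$. Its tangent bundle is stably the complexification of $k$ copies of the adjoint $\mathfrak{su}_n$ bundle (Lemma 6.2). We use this polarization to grade and orient its Fukaya category.

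Let $Z_n$ be the center of $\mathrm{SL}_n$, and let $Z_0\subset Z_n^b$ consist of the tuples with product $1$. A $\mathrm{PGL}_n$ Stokes local system lifts to $\mathrm{SL}_n$, and the formal monodromy of a lift is a well defined point $\nu\in\mathbb T^b/Z_0$. Let $\mathcal M^\vee$ be the stack on which $\nu=1$. It is the degree zero part of the locus of trivial formal monodromy. A character $\theta$ of $(\mathbb T/Z_n)^b$ assigns weights to the lines on one interval of each circle, and so gives a line bundle on $\mathcal M^\vee$. Write $\mathcal M^\vee_\theta$ for its semistable locus.

**Theorem 1.2** (6.1). *For generic $\mu$ and $\theta$, the stack $\mathcal M^\vee_\theta$ is smooth and Deligne–Mumford, and*
$$\operatorname{Fuk}(\mathcal M_\mu)\simeq\operatorname{Perf}(\mathcal M^\vee_\theta).$$

The mirror is proper over the affine moduli space of $\mathcal M^\vee$, and is in general not affine. For $n=2$, the disk with six marked points and the annulus with two on each circle give the Painlevé II and III($D_6$) cases of [BHOS], proved there by handle calculus. The exchange of generic monodromy with resolved trivial monodromy, observed in that article, will come from a general fact about fibers.

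A map $\Pi:X\to(\mathbb C^*)^r$ defines a cover of $X$ with deck group $\Gamma=\mathbb Z^r$. Let $\operatorname{Fuk}^\Gamma(X)$ be the wrapped Fukaya category of branes equipped with a lift to this cover, where we keep only the chords joining the chosen lifts. The deck group acts by $E\mapsto E(\gamma)$, and $\bigoplus_\gamma\operatorname{Hom}(E',E(\gamma))$ is the usual morphism space. For $r=1$, call $E$ *bounded* if for each $E'$ we have $\operatorname{Hom}^*(E',E(d))=0$ for $d\gg0$.

Our main new tool assumes no mirror at all.

**Theorem 1.3** (2.3). *Let $X$ be a smooth affine variety with a volume form, and let $F$ be a generic fiber of a dominant map $X\to\mathbb C^*$. Then*
$$\operatorname{Fuk}(F)\simeq\operatorname{Fuk}^{\mathbb Z}(X)/\{\text{bounded objects}\}.$$

The right side is Serre's description of Proj, in the noncommutative form of [AZ].

**Definition 1.4.** A smooth affine variety $V=\operatorname{Spec}A$ is an *affine mirror* of $X$ if there is a simply connected brane $L_+$ which split-generates $\operatorname{Fuk}(X)$ and has $HW^*(L_+,L_+)=A$, concentrated in degree zero.

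In this case $\Pi$ grades $A$ by $\Gamma$, so the torus $T=\operatorname{Hom}(\Gamma,\mathbb C^*)$ acts on $V$. For $x\in V$, let $\sigma_x\subset\Gamma_{\mathbb R}$ be the cone spanned by the degrees of the homogeneous functions not vanishing at $x$. These form a finite set of rational polyhedral cones. The semistable locus for $\theta\in\Gamma$ is $V^\theta=\{x:\theta\in\sigma_x\}$. We call $\theta$ *generic* if it lies on the boundary in $\Gamma_{\mathbb R}$ of no $\sigma_x$. Then $T$ acts on $V^\theta$ with finite stabilizers.

**Theorem 1.5** (3.1). *If $V$ is an affine mirror of $X$ and $F$ is a generic fiber of a dominant map $\Pi:X\to(\mathbb C^*)^r$, then $\operatorname{Fuk}(F)\simeq\operatorname{Perf}[V^\theta/T]$ for every generic $\theta$.*

The key point is that cutting $X$ along fibers gives a periodic semiorthogonal decomposition of $\operatorname{Fuk}^{\mathbb Z}(X)$, with $\operatorname{Fuk}(F)$ in the middle. This is mirror to the windows of [HL, BFK]. Toric instances of that correspondence were found by computing with skeleta [DK, HZ], and the multiplicative hypertoric case of mirror symmetry is treated in [GMW]. Here we need to know neither a skeleton nor the singular fibers. The use of covers and equivariance follows [Sh] and [HS2, Theorem 1.6], which treats a situation where all fibers are isomorphic.

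The second operation is governed by the Seidel elements of the torus action, recalled in Section 2.1.

**Theorem 1.6** (4.1). *Let $F\to M$ be a principal bundle for an algebraic torus, with $M$ smooth, affine and stably polarized. Suppose $F$ is mirror to a smooth stack $\mathcal Y$ as in Theorem 1.5, with trivial generic stabilizer. Then $M$ is mirror to the locus in $\mathcal Y$ where the Seidel elements equal $1$.*

This is a case of a conjecture of Teleman [Te]; see [LLL, CHLL] for other results in that direction. Our proof reduces it to sheaf theory by the embedding method of [GPS3].

Before taking any quotient, we can already remove the rank hypothesis of [HS2]. As in [HK], deforming the A-side resolves the B-side.

**Theorem 1.7** (5.2). *Let $\widetilde B=\binom BC$ have any rank, with $B$ sub-peelable. The upper cluster variety of $\widetilde B$ with generic coefficients is mirror to the semistable locus of the dual $\mathcal X$ stack, for any generic stability parameter.*

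**Remark 1.8.** Theorem 1.2 does not cover tame poles, ramified or non-regular irregular types, or groups outside type A. Theorems 1.2 and 1.7 take the main result of [HS2] as input. Theorems 1.3, 1.5 and 1.6 are independent of it.

Categories are $\mathbb C$-linear, stable and idempotent complete. Unless a polarization is specified, Fukaya categories are graded by the given algebraic volume form and have trivial background class. In a semiorthogonal decomposition $\langle\mathcal B_1,\mathcal B_2\rangle$ we have $\operatorname{Hom}^*(\mathcal B_2,\mathcal B_1)=0$.

## 2. When fibers are Proj

### 2.1. Recollections

A Liouville sector is *Weinstein* if its convexification and the reduction of its boundary are Weinstein up to deformation. We use the following results of [GPS2].

**(W1)** The Fukaya category of a Weinstein sector is generated by finitely many Lagrangian disks, the cocores and linking disks (Theorem 1.14).

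**(W2)** The Künneth functor for a product of Weinstein sectors is an equivalence (Theorem 1.5 and Corollary 1.18).

**(W3)** Cut a Liouville manifold into two sectors along $F\times\mathbb R$, with $F$ Weinstein and any stop disjoint from the cut. The functor from the pushout of their Fukaya categories over $\operatorname{Fuk}(F)$ is fully faithful. It is an equivalence if both sectors are Weinstein (Theorems 1.28 and 1.35).

These results also hold for $\operatorname{Fuk}^\Gamma$. Indeed, disks lift to the cover, and the functors involved commute with $\Gamma$. Passing to $\Gamma$-orbits replaces each morphism space by the direct sum of its shifts. This operation commutes with colimits and detects both full faithfulness and generation.

Suppose a compact torus $K$ acts, preserving the Liouville form, the stop, and the volume form or polarization. Each $v\in\pi_1K$ moves a brane $L$ around a loop, and so defines a *Seidel element* $s_v\in HW^0(L,L)^\times$. By isotopy invariance [GPS1, §3], these elements are multiplicative in $v$ and commute with morphisms between branes. They are preserved by equivariant deformations, inclusions of sectors and Künneth functors. See [OT] for a coherent version, which we do not need.

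A *potential* on a smooth affine variety is a strictly plurisubharmonic function $\psi$ with the following property. Near the boundary $\{\prod z_i=0\}$ of some normal crossings compactification, $\psi+\sum a_i\log|z_i|$ is smooth for some constants $a_i>0$. Potentials form a convex set and have compact critical loci. Hence $\lambda_\psi=-d\psi\circ J$ gives a Weinstein structure, well defined up to deformation [Se, §4], and equivariantly so. A closed embedding $\iota$ in affine space gives the same structure, since $\log(1+|\iota|^2)$ is a potential.

Over a dense open subset of its target, a dominant map admits a relative normal crossings compactification. The fibers there are equivariantly deformation equivalent, and we call them *generic*. We grade them by the residue of the volume form.

### 2.2. Cutting along fibers

Write $D_3$ for the two-dimensional sector given by a disk with three sides, labeled $-$, $+$ and $0$.

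**Proposition 2.1.** *Let $X$ be smooth and affine with an action of $K$. Let $\pi:X\to\mathbb C^*$ be invariant and dominant on each component, with generic fiber $F$. After an invariant deformation, $X$ is the union of three Weinstein sectors:*

1. *$X_{\rm tri}=F\times D_3$;*
2. *$X_{\rm crit}$, whose boundary is glued to side $0$;*
3. *$X_{\rm mon}$, whose two sides are glued to the sides $\pm$, and which deforms to $F\times T^*[0,1]$ relative to either side.*

*The cover defined by $\pi$ is trivial over each sector. A loop crossing $X_{\rm tri}$ from $-$ to $+$ and returning through $X_{\rm mon}$ has degree one. Either cyclic order of the three sides can be arranged.*

*Proof.* We add a large form from the base, as in Thurston's construction; compare [Mc].

Choose an equivariant projective normal crossings compactification on which $\pi$ extends to a map to $\mathbb P^1$ and whose boundary supports an ample divisor. The corresponding invariant potential $\psi$ has $d\lambda_\psi$ Kähler on the compactification. Let $\Sigma\subset\mathbb C^*$ be the finite set of critical values of $\pi$ on the strata. Write $\nabla\psi=\nabla^v\psi+\nabla^h\psi$ for the parts tangent and orthogonal to the fibers. We need two estimates.

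(a) *Over a compact subset of $\mathbb C^*\setminus\Sigma$, we have $|\nabla^v\psi|^2/(1+|\nabla\psi|)\to\infty$ as $\psi\to\infty$.* Indeed, $\pi$ and the boundary equations $z_i$ are part of a coordinate system, so both gradients are comparable to $\max|z_i|^{-1}$.

(b) *Where $|\log|\pi||$ is large, no function $\psi+\varrho(|\log|\pi||)$ with $\varrho'\ge0$ has a critical point.* Indeed, near a point over $0$ or $\infty$, the vector field $-\sum\operatorname{Re}(z_i\partial_{z_i})$ strictly increases both $\psi$ and $|\log|\pi||$.

Choose a closed smooth disk $\Delta\subset\mathbb C^*$ with $\Sigma$ in its interior. Choose a strictly subharmonic exhaustion $u$ of $\mathbb C^*$ with regular sublevel set $\{u\le0\}=\Delta$, which outside a compact set is an increasing function of $|\log|w||$. Put $\rho=\varphi(u)$, where $\varphi$ is smooth and convex, vanishes on $(-\infty,0]$, and is strictly increasing afterward. The form $\beta_0=-d\rho\circ J$ vanishes on $\Delta$ and has $d\beta_0>0$ elsewhere. Its Liouville field is bounded near $\Delta$, since $d\rho=\varphi'\,du$ and the Laplacian of $\rho$ is at least $\varphi'$ times that of $u$. Let $\mathbb A=\{|\log|w||\le a\}$, with $a$ large.

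*Step 1: a family of domains.* A *base datum* $(B,\beta,g)$ consists of:

- a compact surface $B\subset\mathbb A$ containing $\Delta$ in its interior;
- a one-form $\beta$, equal to $\beta_0$ near $\Delta$, with $d\beta>0$ off $\Delta$ and Liouville field $Y$ pointing outward along $\partial B$;
- a smooth map $g:B\to\mathbb A$, equal to the identity near $\Delta$, with $g(B\setminus\Delta)\cap\Sigma=\varnothing$.

Put
$$\Omega=\{(x,w)\in X\times B:\pi(x)=g(w),\ \psi(x)\le R\},\qquad\lambda=\lambda_\psi+N\beta.$$
Fix a compact family of base data, with $\beta=\beta_0$ and $g=\mathrm{id}$ on a common disk $\Delta'=\{u\le\delta\}$, $\delta>0$. We claim that for $R$ large, and then $N$ large, we get a family of Liouville domains with corners.

Over $\Delta$ the Liouville field $Z$ is $\nabla\psi$, which points outward for large $R$. Off $\Delta$, identify the $d\lambda_\psi$-orthogonal complement of the fibers with $TB$. On it write $d\lambda_\psi=h\,d\beta$ and $\lambda_\psi=\iota_{Y'}d\beta$. Then
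$$Z=\nabla^v\psi+\frac{Y'+NY}{h+N}.$$
The horizontal lift of $Y$ satisfies $|Y\psi|\le C|\nabla\psi|$, with $C$ independent of $R$ and $N$. Choose $R$ so that $|\nabla^v\psi|^2>C|\nabla\psi|$ on $\{\psi\ge R\}$ off $\Delta$, using (a).

Over $\Delta'\setminus\Delta$ we have $h>0$ and $Y'=h\nabla^h\psi$. So $\lambda$ is Liouville there, and $Z\psi\ge|\nabla^v\psi|^2-C|\nabla\psi|>0$ on $\{\psi=R\}$, for every $N$. On the rest of $\Omega$, both $h$ and $Y'$ are bounded. So $d\lambda$ is symplectic for large $N$, and $Z\to\nabla^v\psi+Y$ uniformly. This limit points outward along both boundary faces, which proves the claim. We make all the choices below before choosing $R$ and $N$.

*Step 2: comparison with $X$.* For $(\mathbb A,\beta_0,\mathrm{id})$, the form $\lambda$ comes from the function $\psi+N\rho\circ\pi$. For $0\le t\le N$, the functions $\psi+t\rho\circ\pi$ are exhausting and strictly plurisubharmonic. By (a) and (b), they have no critical points outside $\Omega$. So they define deformation equivalent Liouville structures, and $\Omega$ contains the core of the last one. Thus $\Omega$ completes to a deformation of $X$.

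*Step 3: the cuts.* Choose three disjoint arcs in $\mathbb A\setminus\Delta$. Two of them join the two boundary circles and bound a rectangle $\mathbb A_{\rm mon}$. The third has both ends on one circle and cuts off a disk $\mathbb A_{\rm crit}\supset\Delta$. What remains is a hexagon $\mathbb A_{\rm tri}$. The choice of circle determines the cyclic order of its sides.

Building $\mathbb A$ by attaching handles to a neighborhood of $\Delta$ gives a form $\beta_1$ which equals $\eta\,d\tau$ near each arc and on all of $\mathbb A_{\rm mon}$. Here the arcs are level sets of $\tau$. Deform the identity, through maps $g$ as above, to a map $g_1$ which is constant near $\mathbb A_{\rm tri}$ and depends only on $\tau$ on $\mathbb A_{\rm mon}$. The conditions on $\beta$ are convex, so $(\mathbb A,\beta_1,g_1)$ is joined to $(\mathbb A,\beta_0,\mathrm{id})$ by a path of base data.

For this datum, $\lambda$ is a product form over a neighborhood of $\mathbb A_{\rm tri}$. The three arcs therefore cut $\Omega$ into sectors, and the one over $\mathbb A_{\rm tri}$ is $F\times D_3$.

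Over $\mathbb A_{\rm mon}$ the form is $\lambda_\psi+N\eta\,d\tau$, on the family of fibers over the path $g_1(\tau)$. Contracting this path to either endpoint gives the deformations in (3).

Finally, the convexification of the sector over $\mathbb A_{\rm crit}$ is obtained by changing $\beta_1$ near the third arc. It is thus the domain $\Omega$ of a base datum in which $B$ is a disk. Shrink this disk to $\Delta'$. The Liouville field is then the gradient of a strictly plurisubharmonic function, so the sector is Weinstein. $\square$

### 2.3. Windows

**Lemma 2.2.** *The pushout of $\langle\mathcal B_1,\mathcal B_2\rangle$ along any exact functor $\mathcal B_1\to\mathcal B_1'$ has a decomposition $\langle\mathcal B_1',\mathcal B_2\rangle$. The same holds for the second component.*

*Proof.* The category $\langle\mathcal B_1,\mathcal B_2\rangle$ is the upper triangular gluing of its components along a bimodule $\mathcal N$. A functor out of it consists of functors $G_1,G_2$ and a bimodule map $\mathcal N\to\operatorname{Hom}(G_1-,G_2-)$. By adjunction, the gluing of $\mathcal B_1'$ and $\mathcal B_2$ along the induced bimodule has the universal property of the pushout. $\square$

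For induction we allow extra gradings. Let $\Pi=(\pi,\Pi')$, and write $\Gamma=\mathbb Z\oplus\Gamma'$ accordingly. Call $E\in\operatorname{Fuk}^\Gamma(X)$ *bounded* if for each $E'$ there is $d_0$ such that $\operatorname{Hom}^*(E',E(d,\gamma'))=0$ for all $d\ge d_0$ and all $\gamma'\in\Gamma'$.

**Theorem 2.3.** *In the setting of Proposition 2.1, suppose $K$ preserves $\Pi$ and a volume form. Taking the product with an arc gives a fully faithful functor*
$$\iota:\operatorname{Fuk}^{\Gamma'}(F)\to\operatorname{Fuk}^\Gamma(X)$$
*which commutes with $\Gamma'$ and preserves Seidel elements. It becomes an equivalence after taking the quotient of its target by the bounded objects.*

*Proof.* Put $\mathcal F=\operatorname{Fuk}^{\Gamma'}(F)$ and $\mathcal Q=\operatorname{Fuk}^{\Gamma'}(X_{\rm crit})$. The category $\operatorname{Fuk}(D_3)$ is the derived category of the $A_2$ quiver, and the arcs along the three sides are its indecomposable objects. So, for one of the two cyclic orders, (W2) gives
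$$\operatorname{Fuk}^{\Gamma'}(X_{\rm tri})=\langle\mathcal F^0,\mathcal F^-\rangle=\langle\mathcal F^+,\mathcal F^0\rangle,$$
where each component is the copy of $\mathcal F$ at the indicated side. By Lemma 2.2, the pushout along $\mathcal F^0\to\mathcal Q$ is
$$\mathcal P=\langle\mathcal Q,\mathcal F^-\rangle=\langle\mathcal F^+,\mathcal Q\rangle.$$

Both sides of $X_{\rm mon}$ induce equivalences onto its Fukaya category. By (W3), $\operatorname{Fuk}^\Gamma(X)$ is therefore the colimit of the chain
$$\cdots\to\mathcal P_{-1}\leftarrow\mathcal F_0\to\mathcal P_0\leftarrow\mathcal F_1\to\mathcal P_1\leftarrow\cdots,$$
where $\mathcal P_d=\langle\mathcal Q_d,\mathcal F_d\rangle=\langle\mathcal F_{d+1},\mathcal Q_d\rangle$. The shift by $(1,0)$ raises all indices by one. Starting from $\mathcal F_0$, attach the $\mathcal P_d$ one at a time and apply Lemma 2.2. We obtain
$$\operatorname{Fuk}^\Gamma(X)=\langle\dots,\mathcal Q_1,\mathcal Q_0,\mathcal F_0,\mathcal Q_{-1},\mathcal Q_{-2},\dots\rangle,\tag{2.1}$$
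with each object lying in the span of finitely many consecutive $\mathcal P_d$. Let $\iota$ be the inclusion of $\mathcal F_0$. It is a Künneth functor followed by an equivariant inclusion of sectors, so it preserves Seidel elements. By (2.1), it induces an equivalence onto the quotient by all the $\mathcal Q_d$.

It remains to show that the $\mathcal Q_d$ generate exactly the bounded objects. Any $E'$ has $\operatorname{Hom}^*(E',\mathcal Q_d)=0$ for $d\gg0$, so objects of the $\mathcal Q_d$ are bounded.

Conversely, let $E$ be bounded. For $d\gg0$, the object $E(d,0)$ lies in the span of the $\mathcal P_j$ with $j\ge0$, which is $\langle\dots,\mathcal Q_1,\mathcal Q_0,\mathcal F_0\rangle$. By (W1), $\mathcal F_0$ is generated by finitely many $\Gamma'$-orbits of objects. Hence also $\operatorname{Hom}^*(\mathcal F_0,E(d,0))=0$ for $d\gg0$. So $E(d,0)$ lies in $\langle\dots,\mathcal Q_1,\mathcal Q_0\rangle$. $\square$

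## 3. Fibers and GIT quotients

**Theorem 3.1.** *Let $V=\operatorname{Spec}A$ be an affine mirror of $X$, let $F$ be a generic fiber of a dominant map $\Pi:X\to(\mathbb C^*)^r$, and let $\theta$ be generic. Then*
$$\operatorname{Fuk}(F)\simeq\operatorname{Perf}[V^\theta/T].$$
*Suppose $K$ acts, preserving $\Pi$ and the volume form, and let $f_v\in A$ be the Seidel element of $L_+$. Then $f_v$ is $T$-invariant, and $s_v-f_v$ is nilpotent on every brane in $F$.*

*Proof.* Since $A$ lies in cohomological degree zero, the endomorphism algebra of $L_+$ is formal as a $\Gamma$-graded algebra. So $\operatorname{Fuk}^\Gamma(X)=\operatorname{Perf}[V/T]$, with the shifts acting by characters.

Choose a basis $e_1,\dots,e_r$ of $\Gamma$ with $\theta\in\mathbb Z_{\ge0}e_r$. Let $\Gamma_j$ be the span of $e_{j+1},\dots,e_r$, and let $T_j\subset T$ be its annihilator. Let $F_j$ be a generic fiber of the first $j$ coordinates of $\Pi$, chosen successively so that $F_r$ is a generic fiber of $\Pi$.

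Let $U_j\subset V$ be the open set of points $x$ with the following property. For each $i\le j$, the cone $\sigma_x$ contains a vector $v_i=(0,\dots,0,1,*,\dots,*)$, with $1$ in position $i$.

We claim that $U_j$ is the $T_j$-semistable locus for $(\varepsilon^{j-1},\dots,\varepsilon,1)$, for all small rational $\varepsilon>0$. If the $v_i$ exist, then this vector is a positive combination of their projections to the first $j$ coordinates, by solving a triangular system. Conversely, suppose the projection of $\sigma_x$ contains this vector for arbitrarily small $\varepsilon$. Project further to the first $i$ coordinates, rescale, and let $\varepsilon\to0$. Projections of polyhedral cones are closed, so $v_i$ exists. There are finitely many cones, so the claim follows. In particular $U_r=V^\theta$, since $\theta$ is generic.

We now show by induction that the composite
$$\operatorname{Fuk}^{\Gamma_j}(F_j)\to\operatorname{Fuk}^\Gamma(X)=\operatorname{Perf}[V/T]\to\operatorname{Perf}[U_j/T]$$
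is an equivalence. Here the first arrow is the composite of the functors $\iota$. Assume this for $j-1$. These stacks are smooth, so $\operatorname{Perf}[U_j/T]$ is the quotient of $\operatorname{Perf}[U_{j-1}/T]$ by the complexes supported off $U_j$. By Theorem 2.3, it suffices to show that these are exactly the bounded objects.

Grade $R=A^{T_{j-1}}$ by the $j$th coordinate. The locus $U_{j-1}\setminus U_j$ is cut out by $R_{>0}$. If $E$ is bounded and $f\in R_{>0}$ is homogeneous of degree $\gamma$, then $f^N:E\to E(N\gamma)$ vanishes for large $N$. So $f$ vanishes on the support of $E$.

Conversely, suppose $R_{>0}$ vanishes on the support of $E$. The GIT quotient of $U_{j-1}$ by $T_{j-1}$ is projective over $\operatorname{Spec}R$. Hence for every $E'$,
$$\bigoplus_{\gamma\in\Gamma_{j-1}}\operatorname{Hom}^*(E',E(\gamma))=\operatorname{Ext}^*_{[U_{j-1}/T_{j-1}]}(E',E)$$
is a finite $R$-module. It is killed by a power of the ideal $(R_{>0})$, and $R/(R_{>0})$ lies in nonpositive degrees. So its degrees are bounded above, and $E$ is bounded. This completes the induction.

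Since $K$ preserves $\Pi$, its loops lift to the cover, so $f_v$ has degree zero. Let $L$ be a brane in $F$, with image $L'$ in $X$. Seidel elements commute with morphisms, so $s_v-f_v$ acts by zero on $HW^*(L_+,L')$. This is the cohomology of the perfect complex corresponding to $L'$. An endomorphism of a bounded complex which is zero on cohomology is nilpotent. Now restrict to $V^\theta$. $\square$

## 4. Torus quotients and fibers

Let $F\to M$ be a principal $K_{\mathbb C}$-bundle of smooth affine varieties. A stable polarization of $M$ induces an invariant one on $F$. In this section both Fukaya categories, and the Seidel elements, are defined using these polarizations.

**Theorem 4.1.** *Suppose $\operatorname{Fuk}(F)\simeq\operatorname{Perf}\mathcal Y$, where $\mathcal Y$ is the quotient of a smooth quasi-affine variety by a torus acting generically freely. Suppose $f:\pi_1K\to\mathcal O(\mathcal Y)^\times$ is a homomorphism such that $s_v-f_v$ is nilpotent on every brane. Then $\operatorname{Fuk}(M)$ is equivalent to the category of perfect complexes on the derived fiber $\{f=1\}\subset\mathcal Y$.*

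We use [GPS3, Theorem 1.1 and Proposition 1.3]. For an analytic manifold $Q$ and a closed subanalytic isotropic $\Lambda\subset S^*Q$, these give an equivalence
$$\operatorname{Fuk}(T^*Q,\Lambda)^{\rm op}\simeq\operatorname{Sh}_\Lambda(Q)^c.\tag{4.1}$$
It takes linking disks to corepresentatives of microstalks, and cotangent fibers off the front of $\Lambda$ to corepresentatives of stalks. It takes the functor of an open inclusion to the left adjoint of restriction.

*Proof. Step 1: a model for $F$.* Write the bundle in terms of line bundles, extend them to a compactification of $M$, and choose Hermitian metrics. Let $\ell_i:F\to\mathbb R$ be the logarithms of the norms, and let $P=\{\ell=0\}$ be the unit torus bundle. For small $\delta$, the function $\psi_M+\delta\sum\log\cosh\ell_i$ is a potential on $F$. Its Liouville form is
$$\lambda_M+\langle\xi,\mathsf A\rangle,\qquad\xi_i=\delta\tanh\ell_i,$$
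where $\mathsf A$ is the Chern connection. The Liouville field dilates $\xi$, and along $\xi=0$ it lifts that of $M$. So $F$ is the completion of $F_0=P|_{M_0}\times\{|\xi|\le\delta'\}$, for a Liouville domain $M_0$ and small $\delta'$.

This model follows any deformation of $\lambda_M$. By [GPS3, §7], we may thus assume that $M_0$ is Weinstein and analytic, with subanalytic core $\mathfrak c$. Then $F_0$ is Morse–Bott Weinstein with core $P|_{\mathfrak c}$. Its Fukaya category is generated by cocores through points lying over the critical points of top index in $M_0$.

*Step 2: embedding in cotangent bundles.* By [GPS3, §7], there is an analytic contact embedding of $M_0\times B^{2N+1}$ in a cosphere bundle $S^*Q$, compatible with the polarizations. Here $B^{2N+1}$ is a small Darboux ball and $N$ is large. Multiplying $Q$ by a Euclidean space, we may assume that $M_0$ projects to $Q$ by an embedding. Replacing $Q$ by the double of a tubular neighborhood of the image, we may assume that $Q$ is closed and that $P$ extends to an analytic principal bundle $\varpi:P\to Q$.

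Let $\mathbb O\subset B^{2N+1}$ be a very small standard Legendrian unknot, and put $\Lambda=\mathfrak c\times\mathbb O$. Two points of $\Lambda$ over the same point of $Q$ are close together, so $\Lambda\cap(-\Lambda)=\varnothing$.

The product with a linking disk of $\mathbb O$ gives a fully faithful functor
$$\operatorname{Fuk}(M)\hookrightarrow\operatorname{Fuk}(T^*Q,\Lambda),$$
taking cocores to linking disks. This is the doubling trick of [GPS3], and we recall the reason. The stop lies in a sector $M\times\mathbb C^N\times\mathbb C_{\operatorname{Re}\ge0}$, attached along the subcritical manifold $M\times\mathbb C^N$, whose Fukaya category vanishes. So (W3) embeds the stopped category of this sector. By (W2), that category is $\operatorname{Fuk}(M)\otimes\operatorname{Fuk}(\mathbb C^{N+1},\mathbb O)=\operatorname{Fuk}(M)$.

The canonical form of $T^*P$ is the pullback of that of $T^*Q$, plus $\langle\xi,\mathsf A\rangle$ for any connection $\mathsf A$. So the embedding lifts to an equivariant contact embedding of $F_0\times B^{2N+1}$ in $S^*P$. Changing the connection alters the form by a term vanishing on $\xi=0$, so Gray's theorem corrects for this without moving that locus. The same argument as before gives an embedding
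$$\operatorname{Fuk}(F)\hookrightarrow\operatorname{Fuk}(T^*P,\widetilde\Lambda),\qquad\widetilde\Lambda=\varpi^*\Lambda,$$
which preserves Seidel elements.

*Step 3: base change.* Put $R=\mathbb C[\pi_1K]$. Sheaves in $\operatorname{Sh}_{\widetilde\Lambda}(P)$ are locally constant along the fibers of $\varpi$. Convolution with local systems on $K$ therefore makes this category $R$-linear, with $v\in\pi_1K$ acting by the monodromy $u_v$.

Locally on $Q$, such a sheaf is an object of $\operatorname{Sh}_\Lambda$ with an action of $\pi_1K$. The functor $\varpi^*$ is conservative and preserves colimits. Its left adjoint $\varpi_\sharp$ takes coinvariants, so $\varpi^*\varpi_\sharp=\mathbb C\otimes_R-$. By Barr–Beck,
$$\operatorname{Sh}_\Lambda(Q)=\operatorname{Sh}_{\widetilde\Lambda}(P)\otimes_R\mathbb C.$$
Since $\varpi^*$ preserves microstalks, $\varpi_\sharp$ preserves their corepresentatives. Under (4.1) it thus takes our generators of $\operatorname{Fuk}(F)$ to those of $\operatorname{Fuk}(M)$. Hence
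$$\operatorname{Fuk}(M)\simeq\operatorname{Fuk}(F)\otimes_R\mathbb C.$$

The $R$-linear structure on $\operatorname{Perf}\mathcal Y$ is an $E_2$ map from $R$ to the Hochschild cochains of $\mathcal Y$. By [BFN], these compute $\operatorname{Ext}^*(\Delta_*\mathcal O,\Delta_*\mathcal O)$, where $\Delta$ is the diagonal. The diagonal is affine, so these groups vanish in negative degrees. In degree zero they are the module maps from the structure sheaf of the inertia stack to $\mathcal O_{\mathcal Y}$. This gives $\mathcal O(\mathcal Y)$, because $\mathcal Y$ is smooth with trivial generic stabilizer.

So the linear structure is determined by the functions $u_v\in\mathcal O(\mathcal Y)^\times$, and $\operatorname{Fuk}(M)\simeq\operatorname{Perf}\{u=1\}$.

*Step 4: monodromies are Seidel elements.* Let $y\in P$ lie off the front of $\widetilde\Lambda$. Its orbit has a neighborhood $K\times\mathbb R^a$ off the front, with $a\ge\dim K$. In $\operatorname{Fuk}(T^*(K\times\mathbb R^a))$, the endomorphisms of a cotangent fiber form a Laurent polynomial ring. Each of the families $(u_v)$ and $(s_v)$ is a monomial basis, the latter by [Ab]. So $u_v=c_vs_{\phi v}$, for scalars $c_v$ and an automorphism $\phi$ of $\pi_1K$, independent of $y$.

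To find $c_v$, embed $K\times\mathbb R^a$ equivariantly as an open subset of $\mathbb C^{\dim K}\times\mathbb R^{a-\dim K}$. There $u_v$ becomes $1$, because the target is simply connected. So does $s_v$: it can be computed on the cotangent fiber at the origin, which $K$ preserves together with its canonical brane structure. Hence $c_v=1$. It follows that $u_v=s_{\phi v}$ on $T_y^*P$.

These cotangent fibers split-generate $\operatorname{Fuk}(T^*P,\widetilde\Lambda)$. Indeed, a nonzero sheaf orthogonal to all of them is weakly constructible and supported on the front. At a generic point of its support, its microsupport contains the whole conormal space. This contradicts $\widetilde\Lambda\cap(-\widetilde\Lambda)=\varnothing$.

Let $L$ be the image of one of our generators of $\operatorname{Fuk}(F)$. The endomorphism $u_v-s_{\phi v}$ of $L$ kills every $HW^*(L,T_y^*P)$. As $L$ is a summand of a finite complex of such fibers, this endomorphism is nilpotent. Therefore so is the action of the function $u_v-f_{\phi v}$ on $L$. The supports of the generators cover the reduced stack $\mathcal Y$, so $u_v=f_{\phi v}$. Thus $\{u=1\}=\{f=1\}$. $\square$

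## 5. Cluster varieties and their leaves

### 5.1. Recollections from [HS2]

A skew-symmetrizable matrix is *sub-peelable* if it is a principal submatrix of one which mutations and deletions of sinks or sources reduce to the empty matrix. Let $B$ be such an $m\times m$ matrix, and let $\widetilde B=\binom BC$ have $f$ frozen rows. Write $\mathcal U$ for the spectrum of an upper cluster algebra, and put
$$X=\mathcal U_{\rm prin}(B)\times(\mathbb C^*)^f,\qquad V=\mathcal U_{\rm prin}(-B^{\mathsf T})\times(\mathbb C^*)^f.$$
Denote their initial coordinates by $(x,y,u)$ and $(\check x,\check y,\check u)$, where the first group is mutable. For $v=(v',v'')\in\mathbb Z^m\oplus\mathbb Z^f$, let the circle $v$ act on $X$ with weights $(v',-B^{\mathsf T}v',v'')$.

**Theorem 5.1** ([HS2, Theorem 1.7, §5.2, Lemmas 5.9 and 6.7]).

1. *$X$ is smooth and affine. It has affine mirror $V$, with $L_+$ the positive real locus.*
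2. *The grading defined by $(y^{-1},u)$ is the action of $\widehat H=(\mathbb C^*)^m\times(\mathbb C^*)^f$ on $V$ with weights $\left(\begin{smallmatrix}I&B^{\mathsf T}&0\\0&0&I\end{smallmatrix}\right)$.*
3. *The affine Liouville structure is equivalent, equivariantly for the circles $v$, to one for which the unitary torus $L$ of the initial seed is an exact Lagrangian. With its Lie group spin structure and a rank one local system, $L$ is mirror to a point of the dual seed torus. The holonomy along the orbit of $v$ is the value of $\check y^{v'}\check u^{v''}$ at that point.*

On this torus $s_v$ is the holonomy along the orbit. By (3), and up to a global inversion depending on conventions,
$$f_v=\check y^{v'}\check u^{v''}.\tag{5.1}$$

### 5.2. Arbitrary rank

Define $\Pi_0:X\to(\mathbb C^*)^m$ by the functions $y_i\prod_au_a^{-C_{ai}}$. Its fiber $\mathcal U_t(\widetilde B)$ over $t$ is the cluster variety whose $i$th initial exchange relation has one monomial multiplied by $t_i$. By (2), the dual torus is $H=\{(h,h^C)\}\subset\widehat H$, acting with weights $[I\mid B^{\mathsf T}\mid C^{\mathsf T}]$. The quotient $[V/H]$ is the dual stack $\mathcal X(\widetilde B^\vee)$ of [HS2]. Theorem 3.1 now gives:

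**Theorem 5.2.** *Let $B$ be sub-peelable and $C$ arbitrary. For generic $t$ and $\theta$,*
$$\operatorname{Fuk}(\mathcal U_t(\widetilde B))\simeq\operatorname{Perf}[V^\theta/H].$$

In full rank, all fibers are isomorphic to $\mathcal U_1(\widetilde B)=\mathcal U(\widetilde B)$ and every point is stable, so this agrees with [HS2].

### 5.3. Leaves

Now let $\widetilde B$ have full rank. The lattice $\mathsf N=\ker\widetilde B^{\mathsf T}$ has rank $f$. The compact torus $K$ with $\pi_1K=\mathsf N$ acts on $X$, preserves $\Pi_0$, and rescales the cluster variables of $\mathcal U(\widetilde B)$. For $v\in\mathsf N$, the function (5.1) is the Laurent monomial $\chi^v$ in the cluster coordinates of $\mathcal X(\widetilde B^\vee)$.

Let $\pi:\mathcal U(\widetilde B)\to(\mathbb C^*)^c$ be given by a basis of the $K$-invariant frozen monomials. It determines a subtorus $T_\pi$ of the torus $T_{\rm fr}=(\mathbb C^*)^f$ which rescales $\check u$. If $F$ is a generic fiber of $\pi$, we call $M=F/K_{\mathbb C}$ the *generic leaf*.

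**Theorem 5.3.** *Suppose $K_{\mathbb C}$ acts freely on $F$. Suppose also that the tangent bundle of $\mathcal U(\widetilde B)$ is stably isomorphic, algebraically and equivariantly, to $W\otimes\mathbb C$ for a real representation $W$ of $K$. Let $\epsilon(v)=\pm1$ be the class of the loop $v$ in the stable group $\pi_1\mathrm{SO}(W)$. Then, for the polarization $W$ and a generic character $\theta$ of $T_\pi$,*
$$\operatorname{Fuk}(M)\simeq\operatorname{Perf}\Big[\{\chi^v=\epsilon(v)\text{ for all }v\in\mathsf N\}^\theta\big/T_\pi\Big],$$
*where the equations are imposed in $\mathcal X(\widetilde B^\vee)$. The mirror is a smooth Deligne–Mumford stack.*

*Proof.* Apply Theorem 3.1 to $\Pi=(\Pi_0,\pi(u))$, whose dual torus is $T=H\times T_\pi$. By full rank, the complexified circle actions move the fibers of $\Pi_0$ transitively, and they commute with $K$. So $F$ is equivariantly isomorphic to a generic fiber of $\Pi$.

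Every cone $\sigma_x$ contains the span of the weights of $\check y$ and $\check u$. By full rank, this span surjects onto the rational characters of $H$. So a generic character of $T_\pi$ is generic for $T$. We obtain $\operatorname{Fuk}(F)\simeq\operatorname{Perf}[V^\theta/T]$. The torus $T$ acts freely on the dual seed torus.

We compare the grading and orientation data. The polarization gives an invariant algebraic volume form, whose ratio with the cluster volume form is an invariant unit. A unit is a monomial in every seed, and so is a multiple of a frozen monomial. The ratio is therefore constant on $F$, and the gradings agree.

The bundle $W$ is trivial on $F$, so the orientation data agree too. The loop $v$ changes the resulting spin structure on $W$ by the automorphism $\epsilon(v)$. Hence the Seidel elements for the polarization are $\epsilon(v)s_v$. Theorem 4.1 and (5.1) now give the equivalence, with the equations imposed in the derived sense.

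It remains to see that the $d\log\chi^v$, for $v$ in a basis of $\mathsf N$, are independent on $V^\theta$. Suppose $d\log(\check y^{v'}\check u^{v''})$ vanishes at a point, with $v\in\mathsf N\otimes\mathbb C$. Then $v''=0$, so $B^{\mathsf T}v'=0$. Let $D$ be the symmetrizer, with $BD=-DB^{\mathsf T}$. The cluster symplectic form pairs $d\log\check y^{v'}$ with the vector field of $(Dv',0)\in\operatorname{Lie}\widehat H$, up to a constant; see the proof of [HS2, Lemma 5.9]. So this vector field vanishes at the point.

Now $\operatorname{Lie}T$ is the annihilator of the weights of $K$ on $(y^{-1},u)$. It contains $(Dv',0)$, because $BDv'=0$. Stabilizers on $V^\theta$ are finite, so $v'=0$. $\square$

## 6. Mirror symmetry for wild character varieties

**Theorem 6.1.** *For $S$ as in Definition 1.1 and generic $\mu$ and $\theta$, the stack $\mathcal M^\vee_\theta$ is smooth and Deligne–Mumford, and $\operatorname{Fuk}(\mathcal M_\mu)\simeq\operatorname{Perf}(\mathcal M_\theta^\vee)$.*

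We identify the two sides of Theorem 5.3 for the Fock–Goncharov seed.

### 6.1. Recollections on decorated local systems

Put $\varsigma=(-1)^{n-1}\in Z_n$. A *twisted* $\mathrm{SL}_n$ local system lives on the unit tangent bundle of $S$ and has holonomy $\varsigma$ around the fibers. A nowhere vanishing vector field on $S$ identifies twisted and ordinary local systems. This multiplies the formal monodromy on the $i$th circle by $\varsigma^{\operatorname{rot}_i}$, where the rotation numbers satisfy $\sum\operatorname{rot}_i=\chi(S)$.

A *decoration* of a flag is a choice of vectors in its graded pieces, with determinant one. Let $\mathcal A^\times$ be the space of twisted $\mathrm{SL}_n$ Stokes local systems with decorated flags.

Let $\mathcal L$ be the stack of $\mathrm{PGL}_n$ Stokes local systems. A *pinning* on a boundary interval is a choice of vectors in its $n$ lines, up to a common scalar. Let $\mathcal P\to\mathcal L$ be the torsor of pinnings on all intervals.

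By [HS2, Theorem 1.2 and Corollary 1.8] and the references there, the Fock–Goncharov seed has full rank and is sub-peelable, and
$$\mathcal U(\widetilde B)=\mathcal A^\times,\qquad\mathcal X(\widetilde B^\vee)=\mathcal P.$$
We use the following properties of the coordinates of [FG, §9] and [GS].

**(C1)** The cluster variables are determinants of decorations. If $(e_j)$ and $(e_j')$ are the decorations at the ends of an interval, its frozen variables are $\det(e_1,\dots,e_j,e_1',\dots,e'_{n-j})$.

**(C2)** The torus $T_{\rm fr}$ rescales the pinnings. The map $\mathcal A^\times\to\mathcal L$ expresses each mutable $\mathcal X$ coordinate as a Laurent monomial in cluster variables, with coefficient $1$.

**(C3)** Comparing the two pinnings at a marked point $z$ gives an element $\kappa_z\in\mathbb T/Z_n$. Up to inversion and a constant, its $j$th simple root is $\chi^v$, where $v$ is the weight vector of the $j$th simple coroot acting on the decoration at $z$.

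To see (C3), let $E_\bullet$ be the flag at $z$. The vector $v$ counts the quiver vertices whose determinant uses exactly $j$ vectors of this flag. These vertices give a sequence of points on the affine line $\mathbb P(E_{j+1}/E_{j-1})\setminus\{E_j\}$. Their $\mathcal X$ coordinates are the ratios of consecutive gaps, and the two frozen ones measure the end gaps against the pinnings. So the product telescopes.

### 6.2. The two sides

The torus $\mathbb T^{2p}$ acts on $\mathcal A^\times$ by rescaling decorations. Write $\mathsf N_1$ for its cocharacter lattice.

**Lemma 6.2.** *We have $K_{\mathbb C}=\mathbb T^{2p}/Z_n$. It acts freely on a generic fiber of $\pi$, and the generic leaf is $\mathcal M_\mu$. The polarization hypothesis of Theorem 5.3 holds with $W=\mathfrak{su}_n^{\oplus k}$. The character $\epsilon$ is trivial on $\mathsf N_1$, and equals $(-1)^{k(n-1)}$ on a generator of $\mathsf N/\mathsf N_1=\mathbb Z/n$.*

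*Proof.* The stabilizer in $\mathbb T^{2p}$ of a point is the automorphism group of the underlying Stokes local system. An automorphism preserves the lines on each interval, so it is diagonalizable and its eigenspaces are sums of these lines. The determinant of an eigenspace has trivial total holonomy around $\partial S$. So the corresponding eigenvalues of the formal monodromy have product $\pm1$. For generic formal monodromy, this forces the automorphism to be central.

By (C1), the frozen variables on an interval are coordinates for the transition between its two decorations. Rescaling decorations acts on these transitions by gauge transformations. The invariant frozen monomials are therefore, up to sign, the characters of the formal monodromy. In particular the formal monodromy map is surjective.

So $\mathbb T^{2p}/Z_n$ acts faithfully, rescaling the cluster variables. It has dimension $f=2p(n-1)$, and hence equals $K_{\mathbb C}$. The assertions about the leaf follow.

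Let $U\subset\mathrm{SL}_n$ be maximal unipotent. Then $\mathcal A^\times$ is the quotient by $\mathrm{SL}_n$ of an open subset of $\mathrm{SL}_n^{1-\chi(S)}\times(\mathrm{SL}_n/U)^{2p}$. Let $\mathfrak g$ be the adjoint bundle at a marked point. In equivariant K-theory,
$$T\mathcal A^\times=-\chi(S)\,\mathfrak g+\sum_z\mathfrak g/\mathfrak u_z.$$
Group the marked points into $p$ consecutive pairs. By transversality, each pair contributes $\mathfrak g$ plus a trivial bundle. Equivariant extensions on an affine variety split, so $T\mathcal A^\times$ is stably $\mathfrak g^{\oplus k}$.

The decoration and the next flag give a basis of the fiber at the chosen marked point. This identifies $\mathfrak g$ with the adjoint representation of the corresponding factor of $K$. Finally, a coweight $w$ has class $(-1)^{\langle2\rho,w\rangle}$ in $\pi_1\mathrm{SO}(\mathfrak{su}_n)$, where $2\rho$ is the sum of the positive roots. This is $1$ on coroots and $(-1)^{n-1}$ on the first fundamental coweight. $\square$

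**Lemma 6.3.** *The stack $[\{\chi^v=\epsilon(v)\text{ for all }v\in\mathsf N\}/T_\pi]$ is $\mathcal M^\vee$.*

*Proof.* Let $\mathsf N_0=\{v\in\mathsf N:v''=0\}$. The stabilizer of the frozen variables in $\mathbb T^{2p}$ is a copy of $\mathbb T^b$, so $\mathsf N_0$ is the cocharacter lattice of $\mathbb T^b/Z_n$. In particular it surjects onto $\mathsf N/\mathsf N_1$.

The torus $T_{\rm fr}$ acts transitively on the extensions of a character from $\mathsf N_0$ to $\mathsf N$. The stabilizer is dual to the cokernel of $\mathsf N\to\mathbb Z^f$. By the description of the gauge action above, this cokernel is torsion free, so the stabilizer is $T_\pi$. Our stack is therefore
$$\{\chi^v=\epsilon(v)\text{ for all }v\in\mathsf N_0\}\subset[\mathcal P/T_{\rm fr}]=\mathcal L.$$

Let $a_0\in\mathcal A^\times$ be the point where all initial cluster variables are $1$. For $v\in\mathsf N_0$, the pullback of $\chi^v$ to $\mathcal A^\times$ is a $K$-invariant unit, equal to $1$ at $a_0$ by (C2). So it is a normalized character of the formal monodromy. It descends to $\mathcal L$, so it is a character of $\nu/\nu(a_0)$.

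Conversely, a character of $\nu$ gives an $\widehat H$-invariant unit on $V$, which is a multiple of some $\chi^v$ with $v\in\mathsf N_0$. We have thus identified $\mathsf N_0$ with the character lattice of $\mathbb T^b/Z_0$, and our stack with $\{\nu=\epsilon\cdot\nu(a_0)\}$.

By (C3), the sublattice $\mathsf N_0\cap\mathsf N_1$ corresponds to the $T_{\rm fr}$-invariant characters of the $\kappa_z$. These are the characters of the $\mathrm{PGL}_n$ formal monodromy. As $\epsilon$ is trivial on them, it lies in the subgroup $Z_n^b/Z_0\cong Z_n$. By Lemma 6.2 it has the same order as $\varsigma^k$, namely one or two. Hence $\epsilon=\varsigma^k$.

It remains to compute $\nu(a_0)$. When the frozen variables of an interval are all $1$, (C1) gives $e'_j=(-1)^{j-1}e_{n+1-j}$. Applying this twice multiplies each vector by $\varsigma$. So the twisted formal monodromy of $a_0$ on the $i$th circle is $\varsigma^{p_i}$, and the ordinary one is $\varsigma^{p_i+\operatorname{rot}_i}$. Thus
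$$\nu(a_0)=\varsigma^{p+\chi(S)}=\varsigma^k\in Z_n.$$
Therefore $\epsilon\cdot\nu(a_0)=1$, and our stack is $\{\nu=1\}=\mathcal M^\vee$. $\square$

### 6.3. Proof of Theorem 6.1

By Lemma 6.2, Theorem 5.3 applies and its left side is $\operatorname{Fuk}(\mathcal M_\mu)$. By Lemma 6.3, its right side is the category of perfect complexes on a semistable locus in $\mathcal M^\vee$.

Once the $\kappa_z$ are fixed, the pinnings are determined by one pinning on each circle. So $T_\pi=(\mathbb T/Z_n)^b$, and its characters give the line bundles described in the introduction. The semistable locus is therefore $\mathcal M^\vee_\theta$. It is smooth and Deligne–Mumford by Theorem 5.3. $\square$
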